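\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarka}{Remark}
\newtheorem*{remarksa}{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbU}{\mathbb U}
\newcommand{\HZ}[1]{\mathbb H^{#1}_{\mathbb Z}}
\newcommand{\fM}{\mathfrak M}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
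\title[Discrete spherical maximal functions]{Discrete spherical maximal functions on Heisenberg groups and other nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the maximal operator over lattice points on horizontal spheres in the integer Heisenberg group $\mathbb H^n_{\mathbb Z}$. For finite $p$ it is bounded on $\ell^p$ if and only if $n\ge3$ and $p>n/(n-1)$. We also prove a maximal inequality on all two step groups of horizontal dimension at least nine, and pointwise ergodic theorems. In step three these results fail for every finite $p$, in every dimension. The same example shows that the continuous spherical maximal theorem, in Stein's range, does not extend beyond step two.
\end{abstract}
\maketitle

\section{Introduction}

Let $\HZ n=\Z[i]^n\times\Z$ be the integer Heisenberg group, with multiplication
\[(x,s)\cdot(y,u)=\big(x+y,\ s+u+2\Im(x\cdot\bar y)\big).\]
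We identify $\Z[i]^n$ with $\Z^d$, $d=2n$. For a positive integer $\lambda$ put $S_\lambda=\{y\in\Z^d:|y|^2=\lambda\}$. If this set is not empty, let $\mu_\lambda$ be the uniform probability measure on $S_\lambda\times\{0\}$. We are concerned with the means
\[f*\mu_\lambda(x,s)=\frac1{\#S_\lambda}\sum_{y\in S_\lambda}f\big(x-y,\ s-2\Im(x\cdot\bar y)\big)\]
and their maximal function
\[\fM f=\sup_\lambda|f*\mu_\lambda|.\]

Two lines of work lead to this operator. On the real Heisenberg group, Nevo and Thangavelu \cite{NT} introduced horizontal spherical means in order to prove ergodic theorems. For $d=2n\ge4$ the associated maximal operator is bounded in the range $p>\frac d{d-1}$ of Stein's Euclidean theorem \cite{St}. This was shown by M\"uller and Seeger \cite{MS} and by Narayanan and Thangavelu \cite{NaT}. Roos, Seeger and Srivastava \cite{RSS} found the essentially sharp $L^p\to L^q$ bounds for its local version, and Ryu and Seeger \cite{RS} extended the $L^p$ theorem to all two step Lie groups with $d\ge3$. For higher step, lacunary radii are treated in \cite{GHW}.

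On the lattice $\Z^d$, after a local result of Magyar \cite{Ma97}, it was proved by Magyar, Stein and Wainger \cite{MSW} that the spherical maximal operator is bounded for $d\ge5$ and $p>\frac d{d-2}$. Ionescu \cite{Io} obtained an endpoint bound and Magyar \cite{Ma02} a pointwise ergodic theorem. On discrete groups of step two there are maximal theorems for polynomial averages whose parameter ranges over a ball or an interval \cite{IMSW,IMMS}. As far as we know, no bound with $p<\infty$ was available for lattice spheres in a noncommutative nilpotent group. Our first result settles the question on all Heisenberg groups.

\begin{thm}\label{thm:H}
Let $1\le p<\infty$.

(i) $\fM$ is bounded on $\ell^p(\HZ n)$ if and only if $n\ge3$ and $p>\frac n{n-1}$.

(ii) For $n=2$ the operator is unbounded even if the supremum is restricted to odd $\lambda$.
\end{thm}

Part (i) contains the theorem of Magyar, Stein and Wainger in even dimensions. The familiar obstruction in $\Z^4$ comes from the radii $\lambda=4^k$. The obstruction in (ii) is a different one, caused by the center of the group.

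The continuous theory uses the invertibility of $\rho I+J$ for real $\rho\ne0$ and skew-symmetric $J$, see \cite[Lemma 3.1]{RSS}. Modulo a prime $q\equiv1\pmod4$ such a matrix can lose half of its rank. The Gauss sums of size $q^{-d/2}$ in \cite{MSW} are therefore replaced by operators of norm $q^{-d/4}$. To recover this loss we regard $S_\lambda\times\{0\}$ as a level set of the function $|y|^2+iu$ and use the circle method over $\mathbb Q(i)$. The main new ingredient is a count of the Gaussian rationals near a horizontal line, which is balanced against the number of their real parts.

\subsection*{Groups of step two and of step three}
Let $J_1,\dots,J_m$ be skew-symmetric integer $d\times d$ matrices and write $x^\intercal Jy=(x^\intercal J_ky)_{k=1}^m$. Let $\bbG=\Z^d\times\Z^m$ with the product
\begin{equation}\label{eq:law}
(x,s)\cdot(y,u)=(x+y,\ s+u+x^\intercal Jy),
\end{equation}
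and define $\mu_\lambda$ and $\fM$ as before. No nondegeneracy is assumed.

\begin{thm}\label{thm:two}
If $d\ge9$ and $p>\frac d{d-4}$, then $\fM$ is bounded on $\ell^p(\bbG)$, with a bound depending only on $d$ and $p$.
\end{thm}

One might expect a similar theorem in any step once $d$ is large. This is false. Write $x=(x_1,x')\in\R\times\R^{d-1}$ and consider the vector fields
\begin{equation}\label{eq:fields}
X_1=\partial_{x_1}+6|x'|^2\partial_z,\qquad X_j=\partial_{x_j},\quad 2\le j\le d,
\end{equation}
on $\R^{d+1}$. They generate a stratified Lie algebra of step three and dimension $2d$. Let $G_3$ be the simply connected group with this Lie algebra and put $[v]=\exp(\sum v_jX_j)$. The elements $[v]$, $v\in\Z^d$, generate a discrete subgroup $\bbG_3$. On $\bbG_3$ we let $\mu_\lambda$ be uniform on $\{[v]:v\in S_\lambda\}$.

\begin{thm}\label{thm:three}
(i) For every $d\ge5$ and every $p<\infty$, $\fM$ is unbounded on $\ell^p(\bbG_3)$.

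(ii) Let $d\ge3$ and $p<\max\{\frac32,\frac{d+2}d\}$. Then the operator
\[f\mapsto\sup_{1\le t\le2}\Big|\int_{S^{d-1}}f(g\cdot[tv])\,d\sigma(v)\Big|\]
is unbounded on $L^p(G_3)$.
\end{thm}

\begin{remarksa}
(i) For $d\le4$ the discrete operator is already unbounded on $\Z^d$, and hence on $\bbG_3$.

(ii) Since $\frac{d+2}d>\frac d{d-1}$ for $d\ge3$, the theorem of Ryu and Seeger does not extend to step three for any $d\ge3$.
\end{remarksa}

\subsection*{Pointwise ergodic theorems}
If $\bbG$ acts on the right on a measure space $X$, preserving the measure, we write $f*K(x)=\sum_gf(xg^{-1})K(g)$ for $K\in\ell^1(\bbG)$. The action is \emph{totally ergodic} if all subgroups of finite index act ergodically.

\begin{thm}\label{thm:erg}
(i) Let $\bbG=\HZ n$ with $n\ge3$ and $p>\frac n{n-1}$, or let $\bbG$ and $p$ be as in Theorem \ref{thm:two} with linearly independent $J_1,\dots,J_m$. For every totally ergodic action on a probability space $X$ and every $f\in L^p(X)$,
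\[\lim_{\lambda\to\infty}f*\mu_\lambda=\int_Xf\quad\text{almost everywhere.}\]

(ii) For $d\ge5$ there is a mixing action of $\bbG_3$ with the following property. For every $p<\infty$ there is $f\in L^p$ with $\sup_\lambda|f*\mu_\lambda|=\infty$ on a set of positive measure.
\end{thm}

\subsection*{Further directions}
We do not know whether $\fM$ is of restricted weak type at $p=\frac n{n-1}$. We also do not claim that Theorem \ref{thm:two} is sharp; the only necessary conditions we have are $d\ge5$ and $p>\frac d{d-2}$.

\subsection*{Plan of the paper}
In \S\ref{sec:main} we state three propositions and deduce the maximal inequalities from them. The general $\ell^2$ criterion is proved in \S\ref{sec:crit}. It is applied to the Heisenberg group in \S\ref{sec:H} and to the other two step groups in \S\ref{sec:U}. The counterexamples are in \S\ref{sec:nec}, and Theorem \ref{thm:erg} is proved in \S\ref{sec:erg}.

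\subsection*{Notation}
We put $e(t)=e^{2\pi it}$, and $\|\xi\|$ is the distance from $\xi$ to $\Z^d$ in the maximum norm. The letters $N,R,S$ denote elements of $\{1,2,4,\dots\}$. Implicit constants may depend on the dimensions, on $p$ and on an arbitrarily small $\eps>0$. We use freely that a nonzero Gaussian integer $k$ has $O(|k|^\eps)$ divisors. Averages over finite sets are denoted by $\E$.

\section{Main estimates}\label{sec:main}

We shall use Calder\'on's transference principle \cite{Ca,CW}. If $\bbG$ is nilpotent, $K_\lambda\in\ell^1(\bbG)$, and $f\mapsto\sup_\lambda|f*K_\lambda|$ is bounded on $\ell^p(\bbG)$, then the same bound holds on $L^p(X)$ for every measure preserving action on a $\sigma$-finite space $X$. The analogous statement holds for nilpotent Lie groups and compactly supported measures.

Let $\bbU^d$ be the group \eqref{eq:law} with $x^\intercal Jy=(x_iy_j-x_jy_i)_{i<j}$. It maps to any group \eqref{eq:law} by the homomorphism
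\begin{equation}\label{eq:hom}
(y,u)\mapsto\Big(y,\ \big(\textstyle\sum_{i<j}(J_k)_{ij}u_{ij}\big)_{k=1}^m\Big).
\end{equation}
By transference it suffices to prove Theorem \ref{thm:two} for $\bbU^d$. Until the end of \S\ref{sec:U}, $\bbG$ is either $\HZ n$ with $n\ge3$ or $\bbU^d$ with $d\ge9$.

For $g=(y,u)\in\R^{d+m}$ put $|g|=|y|+|u|^{1/2}$. Let $\nu=d+2m$ and
\[\phi_{(N)}(y,u)=N^{-\nu}\phi(y/N,u/N^2),\qquad W(g)=(1+|g|)^{-\nu-3}.\]
The Hardy--Littlewood operator $\cM f=\sup_N|f|*W_{(N)}$ on $\bbG$ is of weak type $(1,1)$ and bounded on $\ell^2$. If $|\phi|+|\nabla\phi|\le W$, then
\begin{equation}\label{eq:transl}
\sum_{g\in\bbG}\Big(|\phi_{(N)}(gg')-\phi_{(N)}(g)|+|\phi_{(N)}(g'g)-\phi_{(N)}(g)|\Big)\lc\frac{|g'|}N.
\end{equation}
This follows from the mean value theorem if $|g'|\le N$ and is trivial otherwise. The set $\bbG(q)=q\Z^{d+m}$ is a normal subgroup, and its cosets are the residue classes modulo $q$.

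Given $\lambda$, let $N$ be determined by $N^2\le\lambda<4N^2$. A \emph{multiplier} is a family $b=(b_N)$ of smooth functions of $\zeta=(\alpha,\theta)\in\T\times\T^m$. Fix $\chi\in C_c^\infty(\R^d)$ with $0\le\chi\le1$ and $\chi(y)=1$ for $|y|\le2$. Define
\begin{gather*}
K_\lambda[b](y,u)=N^{2-d}\chi(y/N)\int_{\T^{1+m}}b_N(\zeta)\,e\big(\alpha(|y|^2-\lambda)+\theta\cdot u\big)\,d\zeta,\\
M[b]f=\sup_{\lambda\ge1}|f*K_\lambda[b]|.
\end{gather*}
For $d\ge5$ one has the classical estimate $\#S_\lambda\approx\lambda^{d/2-1}$. Hence $K_\lambda[1]=c_\lambda\mu_\lambda$ with $c_\lambda\approx1$.

We define major arcs for the two rings $\cO=\Z\subset\R$ and $\cO=\Z[i]\subset\mathbb C$. The \emph{height} of a number $\zeta$ at scale $N$ is
\[H(\zeta)=\min\{|q|+N^2|q\zeta-a|:\ a,q\in\cO,\ q\ne0\}.\]
The minimum is attained at a coprime pair, and $H(\zeta)\lc N$ by Dirichlet's box principle. Fix $\varphi\in C_c^\infty((-2,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$. Put $\omega_R=1$ if $N<4R$, and
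\begin{equation}\label{eq:omega}
\omega_R(\zeta)=\sum_{a/q:\ |q|\le R}\varphi\big(R^{-1}N^2|q\zeta-a|\big)\qquad\text{if }N\ge4R.
\end{equation}
The sum is over distinct fractions in lowest terms. Its terms have disjoint supports, since a common point would give $|aq'-a'q|\le4R^2/N^2<1$. Thus $\omega_R$ is $\cO$-periodic, $0\le\omega_R\le1$, and
\begin{equation}\label{eq:one}
\omega_R(\zeta)=1\quad\text{if }H(\zeta)\le R.
\end{equation}
Modulo $\cO$, its support has measure $O((R/N)^2)$ in the real case and $O((R/N)^4)$ in the complex case. More precisely, in the complex case
\begin{equation}\label{eq:half}
\int_{\T^2}\omega_R\le9\pi(R/N)^4<\tfrac12\qquad\text{for }N\ge4R.
\end{equation}

On the Heisenberg group we identify $\zeta$ with $\alpha+i\theta$ and use $\cO=\Z[i]$.

\begin{prop}\label{prop:H}
Let $\bbG=\HZ n$, $n\ge3$.

(i) $\|M[\omega_{2R}-\omega_R]f\|_2\lc R^{2-n+\eps}\|f\|_2$.

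(ii) If $N\ge4R$, then outside $S_\lambda\times\{0\}$ we have
\[|K_\lambda[\omega_R]|\lc R^{2+\eps}W_{(N)}+E_{\lambda,R},\]
where $E_{\lambda,R}\ge0$ and $\|E_{\lambda,R}\|_1\lc R^{-2n}$.
\end{prop}

On $\bbU^d$ we use $\cO=\Z$. We regard $\omega_R$ as a function of $\alpha$ and put $\upsilon_S(\theta)=\prod_{i<j}\omega_S(\theta_{ij})$.

\begin{prop}\label{prop:U}
Let $\bbG=\bbU^d$, $d\ge9$. Then
\[\|M[\omega_{2R}-\omega_R]f\|_2+\|M[\omega_R(1-\upsilon_{R^d})]f\|_2\lc R^{2-d/4+\eps}\|f\|_2.\]
\end{prop}

\subsection{Sufficiency in Theorem \ref{thm:H}, given Proposition \ref{prop:H}}
As in \cite{Io}, we use a decomposition with a free parameter $R$. Summing (i) gives
\begin{equation}\label{eq:high}
\|M[1-\omega_R]f\|_2\lc R^{2-n+\eps}\|f\|_2.
\end{equation}
Let $f=\one_F$ with $F$ finite. If $N\ge4R$, then \eqref{eq:half} shows that $0\le K_\lambda[\omega_R]\le\frac12K_\lambda[1]$ on $S_\lambda\times\{0\}$. In the identity $K_\lambda[1]=K_\lambda[\omega_R]+K_\lambda[1-\omega_R]$ this part can be absorbed on the left. By (ii) we get
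\[\fM f\lc R^{2+\eps}\cM f+R^{-2n}+M[1-\omega_R]f+\sum_{N<4R}N^{2-d}f*\one_{\{|y|\le2N,\,u=0\}}.\]
The last sum has $\ell^1$ norm $O(R^2\#F)$. Let $0<\beta<1$ and choose $R\approx C\beta^{-1/(2n-2)}$, with $C$ so large that the constant term contributes at most $\beta/2$. Then
\[\#\{\fM f>\beta\}\lc\big(R^{2+\eps}\beta^{-1}+R^{4-2n+2\eps}\beta^{-2}\big)\#F\lc\beta^{-\frac n{n-1}-\eps}\,\#F.\]
So $\fM$ is of restricted weak type $(p,p)$ for all $p>\frac n{n-1}$, and interpolation gives the strong bounds. \qed

\begin{remarka}
We also have $|K_\lambda[\omega_R]|\lc R^4N^{-2n-2}$ and $|K_\lambda[\omega_1]|\lc W_{(N)}$. Interpolation with (i) shows that the local operator $\sup_{N^2\le\lambda<4N^2}|f*\mu_\lambda|$ maps $\ell^p$ to $\ell^{p'}$ with norm $O(N^{-(2n+2)(1/p-1/p')})$ for $\frac{n+2}n<p\le2$. A point mass shows that this fails for $p<\frac{n+2}n$. This exponent is the discrete counterpart of the corner $Q_3$ in \cite{RSS}.
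\end{remarka}

\subsection{Proof of Theorem \ref{thm:two}, given Proposition \ref{prop:U}}
Since $\omega_R$ does not depend on $\theta$, the kernel $K_\lambda[\omega_R]$ is supported where $u=0$ and $|y|\lc N$, and it is $O(R^2N^{-d})$. The operator
\[f\mapsto\sup_NN^{-d}\sum_{|y|\le N}|f(x-y,s-x^\intercal Jy)|\]
is a discrete maximal Radon transform of degree two. By the theorem of Ionescu, Magyar, Stein and Wainger \cite{IMSW} it is bounded on $\ell^r$ for all $r>1$. Hence $M[\omega_R]$ has norm $O(R^2)$ on $\ell^r$. We take $r$ close to $1$ and interpolate to obtain
\[\|M[\omega_{2R}-\omega_R]f\|_p\lc R^{2-\frac d{2p'}+\eps}\|f\|_p,\qquad1<p\le2.\]
This is summable in $R$ if $p>\frac d{d-4}$. The case $p>2$ follows by interpolation with the trivial bound on $\ell^\infty$. \qed

\subsection{Reduction to a counting problem}
For a real $d\times d$ matrix $B$ let
\[\rho(B)=N^{-d}\,\#\{w\in\Z^d:\ |w|_\infty\le N,\ \|Bw\|\le1/N\}.\]
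Put $J^\theta=\sum_k\theta_kJ_k$ and
\[\varrho(\alpha,\theta)=\min\{\rho(B),\rho(B^\intercal)\},\qquad B=2\alpha I+J^\theta.\]
We measure a multiplier at scale $N$ by
\[\cN_N(b)^2=N^4\,\big|\{\alpha\in\T:b_N(\alpha,\cdot)\not\equiv0\}\big|\ \sup_\theta\int_\T|b_N(\alpha,\theta)|^2\varrho(\alpha,\theta)\,d\alpha.\]
Let $D\ge2$ be an integer. We say that $b$ has \emph{complexity $D$} if
\begin{equation}\label{eq:complex}
b_N(\zeta)=\sum_z\psi_z\big(N^2(\zeta-z)\big)\qquad\text{for }N\ge D.
\end{equation}
Here $z$ ranges over the points of $\mathbb Q^{1+m}$ with a common denominator at most $D$. The functions $\psi_z$ depend only on $z$ modulo $\Z^{1+m}$, vanish outside the ball of radius $D$, and satisfy $|\partial^\gamma\psi_z|\le C_\gamma$ with fixed constants $C_\gamma$.

\begin{prop}\label{prop:crit}
Let $b$ have complexity $D$. Suppose that $\eta\ge D^{-d}$ and $\cN_N(b)\le\eta$ for all $N$. Then
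\[\|M[b]f\|_2\lc\eta\,(\log D)^2\|f\|_2.\]
\end{prop}

\section{Proof of Proposition \ref{prop:crit}}\label{sec:crit}

We first treat a single scale. The scales are then combined by the Rademacher--Menshov inequality in an intermediate range and by a common modulus beyond that range. This way of combining scales follows \cite{IMSW,IMMS} and originates in Bourgain's work \cite{Bo89}.

\subsection{A single scale}
Let
\[G_\alpha(y,u)=N^{-d}\chi(y/N)e(\alpha|y|^2)\int_{\T^m}b_N(\alpha,\theta)e(\theta\cdot u)\,d\theta,\]
so that $K_\lambda[b]=N^2\int_\T e(-\alpha\lambda)G_\alpha\,d\alpha$. We claim that
\begin{equation}\label{eq:single}
\int_\T\|f*G_\alpha\|_2^2\,d\alpha\lc\|f\|_2^2\,\sup_\theta\int_\T|b_N|^2\varrho\,d\alpha.
\end{equation}
Take the Fourier transform in the central variable. At frequency $\theta$, convolution with $G_\alpha$ becomes $b_N(\alpha,\theta)$ times the operator on $\ell^2(\Z^d)$ with matrix
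\[N^{-d}\chi\big(\tfrac{x-y}N\big)\,e(\alpha|x|^2)\,e(\alpha|y|^2)\,e(-y^\intercal Bx).\]
It suffices to show that this matrix has norm $O(\varrho^{1/2})$.

Divide $\Z^d$ into cubes of side $N$. Each cube interacts with $O(1)$ others. After writing $\chi$ as a Fourier integral, we are left with the matrix $N^{-d}e(-y^\intercal Bx)$ for $x\in I$, $y\in I'$, where $I,I'$ are two such cubes. Majorize $\one_{I'}$ by a translated and dilated nonnegative Schwartz function with Fourier support in $[-1/N,1/N]^d$. Poisson summation gives
\begin{align*}
\sum_{y\in I'}\Big|\sum_{x\in I}c(x)e(-y^\intercal Bx)\Big|^2
&\lc N^d\sum_{\substack{x,\tilde x\in I\\ \|B(x-\tilde x)\|\le1/N}}|c(x)c(\tilde x)|\\
&\le N^{2d}\rho(B)\|c\|_2^2.
\end{align*}
Exchanging the roles of $x$ and $y$ gives the same bound with $\rho(B^\intercal)$. This proves \eqref{eq:single}.

By the Cauchy--Schwarz inequality in $\alpha$, the part of $M[b]$ belonging to one scale has norm $O(\eta)$. Below, $C$ denotes constants depending only on $d$ and $m$, and $A$ is a constant which is large compared with them. The scales $N\le D^A$ contribute $O(\eta\log D)$, so we assume from now on that $N>D^A$.

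\subsection{Vector valued kernels}
The terms in \eqref{eq:complex} now have disjoint supports. The intervals $|\alpha-\alpha_0|\le DN^{-2}$ around distinct first coordinates of the points $z=(\alpha_0,\theta_0)$ are also disjoint. We take $z$ modulo $\Z^{1+m}$. Let $\Xi$ be the set of pairs $(\alpha_0,t)$ such that $\psi_z(t,\cdot)\not\equiv0$ for some $z$ with first coordinate $\alpha_0$. Give $\Xi$ the product of counting measure and Lebesgue measure. It does not depend on $N$, and the set of $\alpha$ in the definition of $\cN_N(b)$ has measure $N^{-2}|\Xi|$.

Let $\cH=L^2(\Xi)$ and define $\bK_N:\bbG\to\cH$ by
\[\bK_N(g)(\alpha_0,t)=|\Xi|^{1/2}G_{\alpha_0+t/N^2}(g).\]
We write $|\cdot|$ for the norm in $\cH$. By Cauchy--Schwarz and \eqref{eq:single},
\begin{equation}\label{eq:KN}
|f*K_\lambda[b]|\le|f*\bK_N|,\qquad\|f*\bK_N\|_2\lc\eta\|f\|_2.
\end{equation}
A change of variables in $\theta$ gives
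\begin{equation}\label{eq:form}
\bK_N=\sum_zP_z\,\phi^z_{(N)},\qquad P_z(y,u)=e(\alpha_0|y|^2+\theta_0\cdot u).
\end{equation}
Here the component of $\phi^z(y,u)$ at $(\alpha_0,t)$ is
\[|\Xi|^{1/2}\chi(y)e(t|y|^2)\int\psi_z(t,\vartheta)e(\vartheta\cdot u)\,d\vartheta,\]
and its components at other first coordinates are zero. The sum in \eqref{eq:form} has at most $D^C$ terms, each $P_z$ has period at most $D$, and $|\phi^z|+|\nabla\phi^z|\lc D^CW$.

\begin{lem}\label{lem:orth}
Let $\kappa^z$ be $\cH$-valued functions on $\R^{d+m}$ with $\int\kappa^z=0$ and $|\kappa^z|+|\nabla\kappa^z|\lc D^CW$. Let $T_j$ be convolution with $\sum_zP_z\kappa^z_{(2^j)}$, and put $T_I=\sum_{j\in I}T_j$. Let $\mathcal I$ be a family of disjoint finite intervals in $\{j:2^j>D^A\}$ with $\|T_I\|\lc\eta$ for $I\in\mathcal I$. Then
\[\sum_{I\in\mathcal I}\|T_If\|_2^2\lc\eta^2\log D\,\|f\|_2^2.\]
\end{lem}

\begin{proof}
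Fix a Schwartz function of integral one with Fourier support in the open unit ball, and take its isotropic $L^1$ dilate by $D^2$. Let $k^z_j$ be the Euclidean convolution of this dilate with $\kappa^z_{(2^j)}$. Define $T_j'$ like $T_j$, with $k_j^z$ in place of $\kappa^z_{(2^j)}$.

After rescaling, $k_j^z$ satisfies the same bounds as $\kappa^z$. Moreover
\[|k_j^z-\kappa^z_{(2^j)}|\lc D^C2^{-j}W_{(2^j)}.\]
Hence $\sum_j\|T_j-T_j'\|\lc D^{C-A}\le\eta$, and we may replace $T_j$ by $T_j'$. By Poisson summation, $k^z_j$ has sum zero on every residue class modulo $q$, for every $q\le D^2$.

The operator $T_j'(T_l')^*$ is a convolution. Its kernel is the sum over $z,z'$ of
\[\sum_{g'}P_z(g')\overline{P_{z'}(g'g^{-1})}\ k_j^z(g')\otimes k_l^{z'}(g'g^{-1})^*.\]
The scalar factor is periodic in $g'$ with period at most $D^2$. We may therefore subtract $k_l^{z'}(g^{-1})$ from $k_l^{z'}(g'g^{-1})$. For $j\le l$, \eqref{eq:transl} then bounds the $\ell^1$ norm of the kernel by $O(D^C2^{j-l})$. The case $j>l$ follows by taking adjoints. Consequently
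\[\|T_I'(T_{I'}')^*\|\lc\min\big\{\eta^2,\ D^C2^{-\operatorname{dist}(I,I')}\big\}\]
for $I\neq I'$, and the bound $\eta^2$ holds for $I=I'$. Since $\eta\ge D^{-d}$, the sum over $I'$ is $O(\eta^2\log D)$. Schur's test completes the proof.
\end{proof}

\subsection{Intermediate scales}
Let $q_0=D!$ and choose a power of two $N_0$ with $q_0^A<N_0\le2q_0^A$. Let $2^{j_0}$ be the first scale above $D^A$. There is $s\lc\log D$ such that all scales $2^j$ in $(D^A,N_0^2]$ satisfy $j\le j_0+2^s$. Put $F_j=f*\bK_{2^j}$. The binary expansion of $j-j_0$ gives
\[|F_j|\le|F_{j_0}|+\sum_{l=0}^s\Big(\sum_{0\le k<2^{s-l}}|F_{j_0+(k+1)2^l}-F_{j_0+k2^l}|^2\Big)^{1/2}.\]
For each $l$ we apply Lemma \ref{lem:orth} with $\kappa^z=\phi^z_{(2)}-\phi^z$. The sums $T_I$ telescope, so their norms are $O(\eta)$ by \eqref{eq:KN}. These scales therefore contribute $O(\eta(\log D)^{3/2})$.

\subsection{Large scales}
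Let $N>N_0^2$. Fix a nonnegative $\Phi\in C_c^\infty(\R^{d+m})$ of integral one, and put
\[\Psi_N=q_0^{d+m}\one_{\bbG(q_0)}\Phi_{(N)},\qquad\mathbf P=\sum_zP_z\int\phi^z.\]
A ball of radius $r\ge q_0$ in $\bbG(q_0)$ has $\approx r^\nu q_0^{-d-m}$ elements. By Vitali's covering lemma on each coset, $F\mapsto\sup_N|F|*\Psi_N$ is bounded on $\ell^2$, uniformly in $q_0$. Hence
\begin{equation}\label{eq:factor}
\big\|\sup_N|f*\bK_{N_0}*\Psi_N|\big\|_2\lc\eta\|f\|_2.
\end{equation}
We have
\[\bK_{N_0}*\Psi_N(g)=q_0^{d+m}\sum_{g'\equiv g\ (\mathrm{mod}\ q_0)}\bK_{N_0}(g')\,\Phi_{(N)}(g'^{-1}g).\]
Replace $\Phi_{(N)}(g'^{-1}g)$ by $\Phi_{(N)}(g)$. By \eqref{eq:transl} the error has $\ell^1$ norm $O(D^Cq_0^{d+m}N_0/N)$, and the sum of these norms over $N$ is $O(\eta)$. Each $P_z$ is constant on the residue class of $g$. So what remains is a Riemann sum, equal to
\[\big(\mathbf P(g)+O(D^Cq_0/N_0)\big)\Phi_{(N)}(g).\]
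The new error is dominated by $O(\eta)\cM f$. Thus \eqref{eq:factor} implies
\[\big\|\sup_N|f*(\mathbf P\Phi_{(N)})|\big\|_2\lc\eta\|f\|_2.\]
In particular convolution with $\bK_N-\mathbf P\Phi_{(N)}$ has norm $O(\eta)$ for each $N$. Apply Lemma \ref{lem:orth} to these kernels, with $\kappa^z=\phi^z-\Phi\int\phi^z$ and with intervals consisting of one point. It bounds their maximal operator by $O(\eta(\log D)^{1/2})$. This proves the proposition. \qed

\section{Proof of Proposition \ref{prop:H}}\label{sec:H}

\begin{lem}\label{lem:count}
Let $k=1$ if $\cO=\Z$ and $k=2$ if $\cO=\Z[i]$. For fixed $A\ge1$, the number of $w\in\cO$ with $|w|\le AN$ and $\operatorname{dist}(w\zeta,\cO)\le A/N$ is $O((N/H(\zeta))^k)$.
\end{lem}

\begin{proof}
Let the coprime pair $(a,q)$ realize $H=H(\zeta)$. If $|w|\le AN$ and $|w\zeta-l|\le A/N$ with $l\in\cO$, then
\[|aw-ql|=|q(w\zeta-l)-w(q\zeta-a)|\le AH/N\lc1.\]
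So $aw-ql$ takes $O(1)$ values. Two pairs $(w,l)$ with the same value differ by $j(q,a)$, where $j\in\cO$ and $|j|H\le4AN$. Since $H\lc N$, there are $O((N/H)^k)$ such $j$.
\end{proof}

On the Heisenberg group $B=2\alpha I+J^\theta$ is multiplication by $2\zeta$ on $\mathbb C^n$. Applying the lemma to the coordinates of $2w$ gives
\begin{equation}\label{eq:rhoH}
\varrho(\zeta)\lc H(\zeta)^{-2n}.
\end{equation}

For $0\ne q\in\Z[i]$ let $c(q)=\gcd(\Re q,\Im q)$ and write $q=c(q)q'$. The least positive integer divisible by $q$ is
\[q^*=|q|^2/c(q)=c(q)|q'|^2.\]
A common divisor of $q'$ and $\overline{q'}$ divides $2\Re q'$ and $2\Im q'$, and therefore divides $2$.

\subsection{The \texorpdfstring{$\ell^2$}{l2} estimate}
The multiplier $\omega_{2R}-\omega_R$ vanishes for $N<4R$. Wherever it is nonzero we have $\varrho\lc R^{-2n}$, by \eqref{eq:one} and \eqref{eq:rhoH}. At the scale $N=4R$ this gives $\cN_N^2\lc R^{4-2n}$, which suffices by \eqref{eq:single}.

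For $N\ge8R$ the multiplier is a sum, over reduced fractions $a/q$ with $|q|\le2R$, of the disjointly supported functions $\psi_q(N^2(\zeta-a/q))$, where
\[\psi_q(\beta)=\varphi\Big(\frac{|q\beta|}{2R}\Big)-\one_{|q|\le R}\,\varphi\Big(\frac{|q\beta|}R\Big).\]
Sort the fractions into $O(\log^2(2R))$ classes by the conditions
\[Q\le|q|<2Q,\qquad U\le c(q)<2U,\]
with $Q,U$ powers of two. Let $b_N$ be the sum over one class, and put $b_N=0$ for $N<8R$. Then $b$ has complexity $8R^2$. By Proposition \ref{prop:crit} it is enough to show that
\begin{equation}\label{eq:goal}
\cN_N(b)^2\lc R^{4-2n+\eps}.
\end{equation}

Put $V=4Q^2/U$ and $r=4R/(QN^2)$. The function $b_N$ is supported in the discs of radius $r$ around the fractions in the class. The real and imaginary parts of $a/q$ have denominators dividing $q^*\le V$. Hence
\begin{equation}\label{eq:proj}
|\{\alpha:b_N(\alpha,\cdot)\not\equiv0\}|\lc\min\{1,V^2r\}.
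\end{equation}

Next we count the discs which meet a line $\Im\zeta=\theta$, modulo real integers. Distinct rationals with denominators at most $V$ are $V^{-2}$-separated. So there are $O(1+V^2r)$ possibilities for the imaginary part $\theta_0$ of the center. Fix one of them and let $l\le V$ be its denominator. If $\Im(a/q)=\theta_0$, then $a/q=\bar a/\bar q+2i\theta_0$, and thus $l\bar qa/q\in\Z[i]$. It follows that $q\mid l\bar q$, hence $q'\mid l\overline{q'}$, and finally
\[q'\mid2l.\]
There are therefore $O(R^\eps)$ choices for $q'$, and at most $U$ choices for $c(q)$. Two fractions with the same $q$ and the same imaginary part differ by a real number $t$ with $tq\in\Z[i]$, that is, with $t\in c(q)^{-1}\Z$. This leaves at most $2U$ fractions for each $q$. Altogether $O(R^\eps U^2(1+V^2r))$ discs meet the line, and
\begin{equation}\label{eq:slice}
\sup_\theta\int_\T|b_N|^2\varrho\,d\alpha\lc R^{-2n+\eps}\,r\,U^2(1+V^2r).
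\end{equation}
Since $\min\{1,V^2r\}(1+V^2r)\le2V^2r$, \eqref{eq:proj} and \eqref{eq:slice} give
\[\cN_N(b)^2\lc R^{-2n+\eps}N^4r^2U^2V^2\lc R^{2-2n+\eps}Q^2.\]
As $Q\le2R$, this proves \eqref{eq:goal} and part (i).

\subsection{The kernel estimate}
For $g=(y,u)$ put $k=|y|^2-\lambda+iu$. Thus $k=0$ exactly on $S_\lambda\times\{0\}$. Let $\Theta$ be the Fourier transform on $\R^2$ of the radial function $\varphi(|\cdot|)$. By \eqref{eq:omega},
\[K_\lambda[\omega_R](g)=R^2N^{-d-2}\chi(y/N)\sum_{0<|q|\le R}\frac{\gamma_q(k)}{|q|^2}\,\Theta\Big(\frac{Rk}{|q|N^2}\Big).\]
Here $q$ is taken modulo units, and $\gamma_q(k)=\sum_ae(\Re(a\bar k/q))$ is a sum over the reduced residues modulo $q$. The corresponding sum over all residues equals $|q|^2\one_{q\mid\bar k}$. By M\"obius inversion,
\[|\gamma_q(k)|\le\sum_{\delta\mid q,\ \delta\mid\bar k}|\delta|^2.\]
Let $\tau(k)$ be the number of divisors $\delta$ of $k$ with $|\delta|\le R$. We write $q=\delta q_1$, sum over $q_1$, and use $R/|q|\ge1$ and the decay of $\Theta$. This gives
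\begin{equation}\label{eq:tau}
|K_\lambda[\omega_R](g)|\lc R^2\log(2R)\,\tau(k)\,\chi(y/N)W_{(N)}(g).
\end{equation}

The function $\tau$ is not pointwise $O(R^\eps)$. We control it through high moments, a device due to Bourgain \cite{Bo93} and used for spherical averages in \cite{KL}. Fix $y$ with $|y|\lc N$. We claim that for all $j\ge1$ and $h\in\Z$,
\begin{equation}\label{eq:moment}
N^{-2}\sum_{\substack{hN^2\le u<(h+1)N^2\\k\ne0}}\tau(k)^j\le C_jR\,(1+|h|).
\end{equation}
If $N<R^j$, this follows from the divisor bound $\tau(k)^j\le C_j|k|^{1/(2j)}$.

Let $N\ge R^j$. A $j$-tuple of divisors counted by $\tau(k)^j$ has a least common multiple $\delta\mid k$ with $|\delta|\le R^j$. Each $\delta$ arises from $O_j(R^{1/2})$ tuples. The integers $u$ with $\delta\mid k$ lie in a single residue class modulo $\delta^*$, and $\delta^*\le N^2$. So the left side of \eqref{eq:moment} is at most
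\[C_jR^{1/2}\sum_{0<|\delta|\le R^j}\frac1{\delta^*}\le C_jR^{1/2}\sum_{1\le c\le R^j}\frac1c\sum_{0<|\delta'|\le R^j}\frac1{|\delta'|^2}\le C_j'R.\]
This proves \eqref{eq:moment}.

Where $\tau(k)\le R^{\eps/2}$, the right side of \eqref{eq:tau} is $O(R^{2+\eps}W_{(N)})$. Let $E_{\lambda,R}$ be its restriction to the set where $k\ne0$ and $\tau(k)>R^{\eps/2}$. On this set $\tau\le R^{-\eps(j-1)/2}\tau^j$. By \eqref{eq:moment},
\[\|E_{\lambda,R}\|_1\le C_jR^{4-\eps(j-1)/2}.\]
Part (ii) follows by taking $j$ large. \qed

\section{Proof of Proposition \ref{prop:U}}\label{sec:U}

On $\bbU^d$ we have the two bounds
\begin{equation}\label{eq:rhoU}
\varrho(\alpha,\theta)\lc H(\alpha)^{-d/2},\qquad\varrho(\alpha,\theta)\lc H(\theta_{ij})^{-1}\quad(i<j).
\end{equation}
For the second, fix all coordinates of $w$ except $w_j$. The $i$th coordinate of $Bw$ is then $\theta_{ij}w_j$ plus a constant. Lemma \ref{lem:count}, applied to differences of admissible $w_j$, leaves $O(N/H(\theta_{ij}))$ choices.

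The first bound is a variant of an inequality of Bentkus and G\"otze \cite{BG}. Let $Y$ and $Y'$ be the sets counted in $\rho(B)$ and $\rho(B^\intercal)$. Some vector has at least $(5N)^{-d}\,\#Y\,\#Y'$ representations $w+w'$ with $w\in Y$, $w'\in Y'$. Subtracting one representation from all the others, we obtain that many vectors $v$ with $|v|_\infty\le2N$ and $\|Bv\|,\|B^\intercal v\|\le2/N$. Since $B+B^\intercal=4\alpha I$, they satisfy $\|4\alpha v\|\le4/N$. Lemma \ref{lem:count} now gives $\rho(B)\rho(B^\intercal)\lc H(\alpha)^{-d}$, as required.

Let $a$ be either $\omega_R$ or $\omega_{2R}-\omega_R$. Its support in $\alpha$ has measure $O(R^2N^{-2})$. For $S\ge R$ the multipliers $a\upsilon_S$ and $a(\upsilon_{2S}-\upsilon_S)$ have complexity $(8S)^{m+1}$. If $\upsilon_{2S}(\theta)\ne\upsilon_S(\theta)$, then some $\theta_{ij}$ has height greater than $S$. By \eqref{eq:rhoU},
\[\cN_N\big(a(\upsilon_{2S}-\upsilon_S)\big)\lc R^2S^{-1/2}.\]
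We apply Proposition \ref{prop:crit} and sum over $S\ge R^d$ to get
\[\|M[a(1-\upsilon_{R^d})]f\|_2\lc R^{2-d/3}\|f\|_2.\]
It remains to treat $b=(\omega_{2R}-\omega_R)\upsilon_{R^d}$. Where $b_N\ne0$ we have $H(\alpha)>R$, so $\cN_N(b)\lc R^{2-d/4}$. One more application of Proposition \ref{prop:crit} finishes the proof. \qed

\section{Necessary conditions for maximal operators}\label{sec:nec}

\subsection{A point mass}
If $\fM$ is bounded on $\ell^p(\HZ n)$, then by transference it is bounded on the quotient $\Z^d$. Testing on a point mass in $\Z^d$ gives $\sum_\lambda(\#S_\lambda)^{1-p}<\infty$, the sum being over nonempty spheres. For $d\ge5$ this forces $p>\frac d{d-2}=\frac n{n-1}$. For $d\le4$ it is impossible, because $1\le\#S_{4^k}\le24$. This completes the proof of Theorem \ref{thm:H}(i).

\subsection{A product over primes}
The remaining discrete examples come from a Kakeya type configuration in $\F_q^3$, which gains a factor $1+c/q$ at the prime $q$. Congruence obstructions were used earlier by Zienkiewicz for lacunary radii in $\Z^d$, see \cite{Hu}.

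Let $\bbG$ be $\HZ2$ or $\bbG_3$, and in the first case write $[v]=(v,0)$. We call a distribution \emph{almost uniform} on a set if its total variation distance from the uniform distribution is $O(1/q)$.

\begin{lem}\label{lem:primes}
Let $\mathcal P$ be a set of odd primes with $\sum_{q\in\mathcal P}1/q=\infty$. Suppose that for each $q\in\mathcal P$ the group acts on a finite set $X_q$, and that the action of $[v]$ depends only on $v$ modulo $q$. Suppose also that there are maps
\[\pi:X_q\to\F_q^2\times\F_q,\qquad\mathbf a:X_q\to\F_q^2,\qquad F_{a,\kappa}:\F_q^2\to\F_q,\]
where $a\in\F_q^2$ and $\kappa\in\F_q$, with the following properties.
\begin{enumerate}
\item[(a)] For uniform $\xi\in X_q$, each of $\pi(\xi)$ and $\mathbf a(\xi)$ is almost uniform.
\item[(b)] For every $w$, the map $\kappa\mapsto F_{a,\kappa}(w)$ is bijective for at least half of all $a$.
\item[(c)] Let $\xi$ lie outside an exceptional set of density $O(1/q)$. For every $\kappa$ there is $t\in\F_q$ such that, for $v$ uniform on $\{v\in\F_q^d:|v|^2=t\}$, the point $\pi(\xi[v])$ is almost uniform on the graph of $F_{\mathbf a(\xi),\kappa}$.
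\end{enumerate}
Then $f\mapsto\sup_{\lambda\text{ odd}}|f*\mu_\lambda|$ is unbounded on $\ell^p(\bbG)$ for every $p<\infty$.
\end{lem}

\begin{proof}
Let $q\in\mathcal P$ be large. Choose $\kappa(a)$, $a\in\F_q^2$, independently and uniformly at random, and put
\[Z(w,z)=\#\{a:F_{a,\kappa(a)}(w)=z\}.\]
By (b), $Z(w,z)$ is the sum of a binomial variable of variance $\approx q$ and an independent variable. It takes each value with probability $O(q^{-1/2})$, so the expectation of $|Z(w,z)-q|$ is $\gtrsim q^{1/2}$. Fix a choice of the $\kappa(a)$ with $\E_{w,z}|Z-q|\gtrsim q^{1/2}$, and let $\phi=\operatorname{sgn}(Z-q)$. Then
\[\E_{a,w}\,\phi\big(w,F_{a,\kappa(a)}(w)\big)-\E\phi=\E_{w,z}\,\phi\cdot(Z/q-1)\gtrsim q^{-1/2}.\]

Let $A_t$ denote the average over $\{v\in\F_q^d:|v|^2=t\}$, acting on functions on $X_q$. Choose $t(\xi)$ by (c) with $\kappa=\kappa(\mathbf a(\xi))$, and arbitrarily on the exceptional set. The errors in (a) and (c) are $O(1/q)$. Hence $\phi_q=\phi\circ\pi$ satisfies
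\[\E_\xi A_{t(\xi)}\phi_q(\xi)\ge\E\phi_q+cq^{-1/2}.\]
For $0<\delta\le\frac12$ the function $f_q=1+\delta\phi_q$ is positive, and by Taylor's formula
\[(\E f_q^p)^{1/p}\le1+\delta\,\E\phi_q+C_p\delta^2.\]
With $\delta=cq^{-1/2}/(2C_p)$ we obtain, for some $c_p>0$,
\begin{equation}\label{eq:gain}
\E\max_tA_tf_q\ge(1+c_p/q)\,(\E f_q^p)^{1/p}.
\end{equation}

Now take finitely many large primes in $\mathcal P$, with product $Q$. Let $\bbG$ act diagonally on $X=\prod X_q$ and let $f=\bigotimes f_q$. Fix $\xi\in X$ and a residue $t$ modulo $Q$. Average $f(\xi[v])$ over those $v\in\Z^d$ with $|v|\le L$ for which $|v|^2$ is odd and congruent to $t$. This is a convex combination of the numbers $f*\mu_\lambda(\xi)$ with $\lambda$ odd. By the Chinese remainder theorem it tends to $\prod_qA_tf_q(\xi_q)$ as $L\to\infty$. Since the residues of $t$ modulo the different primes can be chosen freely,
\[\sup_{\lambda\text{ odd}}f*\mu_\lambda(\xi)\ge\prod_q\max_tA_tf_q(\xi_q).\]
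By \eqref{eq:gain} the maximal operator has norm at least $\prod_q(1+c_p/q)$ on $L^p(X)$. These products are unbounded, and the lemma follows by transference.
\end{proof}

\subsection{Proof of Theorem \ref{thm:H}(ii)}
Let $\mathcal P$ consist of the primes $q\equiv1\pmod4$, and let $X_q=\bbG/\bbG(q)$. A square root of $-1$ in $\F_q$ defines a ring homomorphism $k\mapsto k^+$ from $\Z[i]$ to $\F_q$. Put $k^-=(\bar k)^+$. The function $h(x,s)=|x|^2+is$ satisfies
\[h\big((x,s)[v]\big)=h(x,s)+|v|^2+2x\cdot\bar v.\]
The map $(x,s)\mapsto(x^+,x^-,h^+)$ is a bijection from $X_q$ to $\F_q^5$. Define
\[\pi(x,s)=(x^-,h^+),\qquad\mathbf a(x,s)=x^+,\qquad F_{a,\kappa}(w)=2a\cdot w+\kappa.\]
Properties (a) and (b) are clear.

Modulo $q$ the sphere is given by $v^+\cdot v^-=t$. Each nonzero $v^-\in\F_q^2$ occurs on it $q$ times, and $v^-=0$ occurs at most $q^2$ times. So $w=x^-+v^-$ is almost uniform. Moreover
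\[\pi\big((x,s)[v]\big)=\big(w,F_{x^+,\kappa}(w)\big),\qquad\kappa=t+h(x,s)^+-2x^+\cdot x^-.\]
This gives (c), and Lemma \ref{lem:primes} applies. \qed

\subsection{Proof of Theorem \ref{thm:three}(i)}
The group $G_3$ acts on the right on $\R^{d+1}$, preserving Lebesgue measure. The element $[v]$ acts by the time one flow of $\sum v_jX_j$. By \eqref{eq:fields} this flow increases $z$ by $6v_1\int_0^1|x'+rv'|^2\,dr$. With $y=x+v$ this can be written as
\begin{equation}\label{eq:flow}
(x,z)[v]=\Big(y,\ z+v_1\big(3|x'|^2+3|y'|^2+v_1^2-|v|^2\big)\Big).
\end{equation}
Thus, on a sphere with a given center and radius, the last coordinate depends only on $y_1$ and $|y'|^2$, however large $d$ is.

Formula \eqref{eq:flow} has integer coefficients, so $\bbG_3$ acts on $X_q=\F_q^{d+1}$ for every odd prime $q$. Define
\begin{gather*}
\pi(x,z)=(x_1,|x'|^2,z),\qquad\mathbf a(x,z)=(x_1,z),\\
F_{a,\kappa}(w)=a_2+(w_1-a_1)\big(3w_2+(w_1-a_1)^2+\kappa\big).
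\end{gather*}
The map in (b) is bijective whenever $a_1\ne w_1$. Recall that a nondegenerate quadratic form in $k\ge3$ variables over $\F_q$ takes each value $q^{k-1}(1+O(1/q))$ times. This gives (a), and it shows that the set where $|x'|^2=0$ has density $O(1/q)$.

Let $|x'|^2\ne0$ and $|v|^2=t$. By \eqref{eq:flow}, the point $\pi((x,z)[v])$ lies on the graph of $F_{\mathbf a(x,z),\kappa}$ with $\kappa=3|x'|^2-t$. Its first two coordinates are
\[w=\big(x_1+v_1,\ |x'|^2+2x'\cdot v'+t-v_1^2\big),\]
which is a bijective function of $(v_1,x'\cdot v')$. The vectors $e_1$ and $(0,x')$ span a nondegenerate plane, whose orthogonal complement is nondegenerate of dimension $d-2\ge3$. Hence $(v_1,x'\cdot v')$ is almost uniform when $v$ is uniform on the sphere. This gives (c), and Lemma \ref{lem:primes} applies. \qed

\subsection{Proof of Theorem \ref{thm:three}(ii)}
By transference it suffices to disprove the inequality for the action \eqref{eq:flow} on $\R^{d+1}$. Let $r\in\{0,1\}$ and consider, for small $\delta$ and a large constant $C$,
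\[E=\big\{(y,z):\ |y_1|\le\delta,\ \big||y'|^2-r\big|\le\delta,\ |z|\le C\delta\big\}.\]
We test on a continuous majorant of $\one_E$ of comparable norm. Let $x$ be near $e_1+e_3$, let $1\le t\le2$, and put
\[z=x_1\big(3|x'|^2+3r+x_1^2-t^2\big).\]
Then $|\partial z/\partial t|\approx1$. By \eqref{eq:flow}, a point $(x,z)[v]$ with $|v|=t$ belongs to $E$ as soon as $y=x+v$ satisfies the first two conditions defining $E$.

Let $r=1$. For $x=e_1+e_3$ and $t=\sqrt3$, the hypersurfaces $|y-x|=t$, $y_1=0$ and $|y'|=1$ meet transversally at $y=e_2$. So the maximal function is $\gtrsim\delta^2$ on a fixed open set. Since $|E|\approx\delta^3$, boundedness requires $p\ge\frac32$.

Let $r=0$ and $|t-|x||\le c\delta^{1/2}$ with $c$ small. Near the origin the sphere $|y-x|=t$ is a graph over the variables $y_j$, $j\ne3$. Its part with $|y_1|\le\delta$ and $|y'|\le\delta^{1/2}$ has measure $\gtrsim\delta^{d/2}$. So the maximal function is $\gtrsim\delta^{d/2}$ on a set of measure $\gtrsim\delta^{1/2}$. Since $|E|\approx\delta^{(d+3)/2}$, boundedness requires $p\ge\frac{d+2}d$. \qed

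\section{Implications for ergodic averages}\label{sec:erg}

\subsection{Proof of Theorem \ref{thm:erg}(i)}
If the $J_k$ are linearly independent, the image of \eqref{eq:hom} has finite index. A totally ergodic action then pulls back to a totally ergodic action of $\bbU^d$. So we may assume that $\bbG$ is $\HZ n$ or $\bbU^d$. By the transferred maximal inequality and density, it suffices to prove that $f*K_\lambda[1]\to0$ almost everywhere for $f\in L^2(X)$ of mean zero.

Let $b=\omega_R$ on $\HZ n$ and $b=\omega_R\upsilon_{R^d}$ on $\bbU^d$. By \eqref{eq:high}, Proposition \ref{prop:U} and transference, there is $c>0$ with
\begin{equation}\label{eq:tail}
\big\|\sup_\lambda|f*K_\lambda[1-b]|\big\|_{L^2(X)}\lc R^{-c}\|f\|_{L^2(X)}.
\end{equation}
Fix $R$. The computation leading to \eqref{eq:form} shows that, for large $\lambda$, $K_\lambda[b]$ is a finite sum $\sum_zP_z\phi^{z,\lambda}_{(N)}$. The functions $\phi^{z,\lambda}$ lie in a bounded subset of the Schwartz class. Let $q$ be a common period of the $P_z$.

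Suppose first that $f(x)=F(x)-F(x\gamma)$ with $F\in L^\infty(X)$ and $\gamma\in\bbG(q)$. By \eqref{eq:transl},
\[\|f*K_\lambda[b]\|_\infty\le\|F\|_\infty\sum_g\big|K_\lambda[b](g)-K_\lambda[b](\gamma g)\big|\to0.\]
As $\bbG(q)$ acts ergodically, these functions span a dense subspace of the mean zero functions in $L^2(X)$. Also $|K_\lambda[b]|\le C_RW_{(N)}$, so $\sup_\lambda|f*K_\lambda[b]|$ is bounded on $L^2(X)$. Hence $f*K_\lambda[b]\to0$ almost everywhere for every $f\in L^2(X)$ of mean zero. By \eqref{eq:tail},
\[\big\|\limsup_{\lambda\to\infty}|f*K_\lambda[1]|\big\|_2\lc R^{-c}\|f\|_2,\]
and we let $R\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:erg}(ii)}
Let $\bbG_3$ act by shifts on $X=[0,1]^{\bbG_3\times\Z}$. This action is mixing and essentially free, and it commutes with the ergodic shift in the second index. Suppose that for some $p<\infty$ we have $\sup_\lambda|f*\mu_\lambda|<\infty$ almost everywhere for all $f\in L^p(X)$. For positive operators commuting with an ergodic transformation, Sawyer's theorem \cite{Sa} then gives the weak type $(p,p)$ maximal inequality. By interpolation the maximal operator is bounded on $L^{2p}(X)$.

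Let $f\ge0$ be finitely supported on $\bbG_3$, and let $F$ be a finite set containing its support. Choose $Y\subset X$ of positive measure such that the sets $Yg$, $g\in F$, are disjoint. Define $\tilde f(yg)=f(g)$ for $y\in Y$, $g\in F$, and $\tilde f=0$ elsewhere. Then $\tilde f*\mu_\lambda(yg)\ge f*\mu_\lambda(g)$ for these $y$ and $g$. Hence $\|\fM f\|_{\ell^{2p}(F)}\lc\|f\|_{2p}$ uniformly in $F$, which contradicts Theorem \ref{thm:three}(i). \qed

\end{document}
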